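\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,a4}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}\,}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hG}{\widehat G}
\newcommand{\hK}{\widehat K}
\newcommand{\Proof}{\noindent\textit{Proof:} }
\newcommand{\done}{\hfill$\square$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title{Independent KPZ fixed points for multi-class queues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nonlinear fluctuating hydrodynamics predicts that a one-dimensional system with several conservation laws splits on large scales into normal modes, which evolve independently and are generically of KPZ type. We prove this for a line of exponential queues whose classes of customer have different service rates and overtake one another. Equivalently, the model is an exclusion process with classes $0,\dots,m$, in which class $i$ passes class $j<i$ at rate $\tau_i-\nu_j$. For every $m$ and all positive densities, the $m$ modes converge to KPZ fixed points driven by independent directed landscapes. The case $m=2$ is the totally asymmetric Arndt--Heinzel--Rittenberg model with arbitrary rates, for which the prediction was made by Ferrari, Sasamoto and Spohn. In general no mode is autonomous. The proof uses \textit{interchangeability} of exponential servers to show that, for each mode, the overtakings which destroy autonomy do not affect the law of a suitable forecast of its future. No knowledge of the stationary distributions is needed.
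\end{abstract}

\section{Introduction}

Two exponential servers in tandem can be placed in either order without changing the law of their output. This is Weber's \textit{interchangeability} theorem \cite{W79}. Martin and Prabhakar \cite{MP} extended it to queues with priority classes, and used it to prove that the multi-class arrival processes constructed in \cite{FM} are fixed points. Their argument depends on all classes being served at the same rate. The highest few classes, taken together, then form a one-class system of their own.

In this paper we let the rates depend on the class. Each class now influences all the others, and a long line of queues becomes a system of coupled conservation laws. For such systems van Beijeren \cite{vB}, Ferrari, Sasamoto and Spohn \cite{FSS} and Spohn \cite{Sp} have formulated a \textit{decoupling hypothesis}. One diagonalises the linearised hydrodynamic equations to obtain \textit{normal modes}, which travel at different speeds. If each mode has a non-zero quadratic self-interaction, then the modes should become independent. Each should behave like a scalar system in the KPZ class, with fluctuations of order $t^{1/3}$ over distances of order $t^{2/3}$. The test case in \cite{FSS} was the two-species exclusion process of Arndt, Heinzel and Rittenberg (AHR) \cite{AHR}, for which the hypothesis was checked numerically.

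We prove the hypothesis for the totally asymmetric AHR model with arbitrary rates, and for a family of models with any number of conservation laws. The limit of each mode is the KPZ fixed point of \cite{MQR}. We obtain it jointly at several times, and for a broad class of initial conditions.

For a single conservation law much is known, and a proof of universality for last-passage percolation has recently been announced \cite{BYZ}. For several, the closest result is that of Chen, de Gier, Hiki, Sasamoto and Usui \cite{CGHSU}. They consider the AHR model with rates for which product measures are stationary, started from a step--Bernoulli configuration. They show that a joint current distribution converges to the product of a GUE Tracy--Widom law and a Gaussian law. Ferrari and Gernholt \cite{FG} prove decoupling of two-point functions in the equal-rate case, where the modes are autonomous. When the asymmetry vanishes with the scale, stochastic Burgers equations have been derived in \cite{BFS,CGMO}. We know of no earlier proof of convergence to several KPZ fixed points for a system with fixed rates whose modes act on one another.

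Section \ref{two} gives an informal account of the result and the method for two classes of customer. The general model is defined in Section \ref{model}, and its normal modes in Section \ref{modes}. Section \ref{inter} states the interchangeability property that we need, and Section \ref{lpp} collects estimates for last-passage percolation.

The central construction, a forecast whose law evolves as a martingale, is in Section \ref{forecast}. The main result is Theorem \ref{main}, in Section \ref{mainsec}. Two of its ingredients are proved afterwards, in Sections \ref{limitproof} and \ref{interproof}. Section \ref{examples} treats periodic and stationary initial conditions, and says what is left open.

\section{Two classes of customer}\label{two}

\subsection{Queues with overtaking}
Each site of $\ZZ$ holds a particle of class $0$, $1$ or $2$, and neighbours are exchanged as follows:
\[
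20\to02\ \text{ at rate }1,\qquad 10\to01\ \text{ at rate }\alpha,\qquad 21\to12\ \text{ at rate }\beta .
\]
Here $\alpha,\beta>0$ are arbitrary. Regard each $0$ as a server, and the run of other particles to its left as its queue. The two classes of customer are served at rates $1$ and $\alpha$, and class 2 overtakes class 1 within a queue at rate $\beta$. If we write $+,0,-$ for $2,1,0$, this is the AHR model.

\subsection{The two modes}
Let the densities be $p_0,p_1,p_2>0$. Define $a\in(0,\min(1,\alpha))$ and $b\in(0,\min(1,\beta))$ by
\[
\frac{p_2}{1-a}+\frac{p_1}{\alpha-a}=\frac{p_0}{a},\qquad
\frac{p_0}{1-b}+\frac{p_1}{\beta-b}=\frac{p_2}{b}.
\]
Let $K_i(x,t)$ be the net number of class-$i$ particles that cross the segment from $(0,0)$ to $(x,t)$ from left to right. The heights of the two modes are
\[
h_1=t-\frac{K_2}{1-a}-\frac{K_1}{\alpha-a}+\frac{K_0}{a},\qquad
h_2=t-\frac{K_2}{b}+\frac{K_1}{\beta-b}+\frac{K_0}{1-b}.
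\]

\begin{theorem}\label{twothm}
Let $c_1<c_2$ and $\kappa_1,\kappa_2>0$ be the constants in (\ref{const}). Start the process from the stationary distribution with densities $(p_0,p_1,p_2)$ described in Section \ref{ahr}. Then as $t\to\infty$,
\[
\left(\frac{h_1(\lfloor c_1t\rfloor,t)}{(\kappa_1t)^{1/3}},\ \frac{h_2(\lfloor c_2t\rfloor,t)}{(\kappa_2t)^{1/3}}\right)
\]
converges in law to a pair of independent Baik--Rains variables. If instead the initial configuration is periodic with these densities, the limit is $2^{-2/3}$ times a pair of independent GOE Tracy--Widom variables.
\end{theorem}

\subsection{Removing the overtaking using interchangeability}
If $\beta$ were $0$, customers would keep their order. Their departure times would then be last-passage times, with one row of exponential weights for each customer. Now two customers can exchange places only when they are next to each other in the same queue. This is exactly the situation in which the two rows are interchangeable: the exchange does not alter the law of the future of any other customer.

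So at time $s$ we make a \textit{forecast} of $h_1$ at a later time, computed as if there were to be no more overtaking. An overtaking does not change the law of the forecast, and a service changes it by a martingale increment. Near the final time the forecast is accurate. Hence $h_1$ has nearly the same law as the forecast made at time $0$, which is a last-passage time.

For $h_2$ we argue in the same way, now ignoring the exchanges $10\to01$. The two forecasts use disjoint stretches of the line, and this gives independence.

Two points need care. Overtaking changes which customers lie ahead of a given one, so the forecast must be aimed at prescribed numbers of customers of each class. We arrange this by adding fictitious particles. We also need to know that the real system follows roughly the expected course. This is proved by an induction which uses the forecasts for all the modes together.

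\section{Multi-class model}\label{model}

Fix $m\ge1$ and real numbers $\tau_1,\dots,\tau_m$ and $\nu_0,\dots,\nu_{m-1}$, with $\tau_i>\nu_j$ whenever $i>j$. A configuration is an element $\eta$ of $\{0,\dots,m\}^\ZZ$. Bond $x$ joins the sites $x$ and $x+1$. If $\eta(x)=i>j=\eta(x+1)$, the two particles are exchanged at rate
\begin{equation}\label{rates}
\tau_i-\nu_j .
\end{equation}
Rates of this form were considered by Cantini \cite{C}. Section \ref{two} is the case $\tau_2=1$, $\tau_1=\alpha$, $\nu_1=1-\beta$, $\nu_0=0$.

Let $e_0,\dots,e_m$ be the standard basis of $\RR^{m+1}$, and let $\one$ be their sum. Define $K(x,t)\in\ZZ^{m+1}$ by
\[
K(0,0)=0,\qquad K(x,t)-K(x-1,t)=-e_{\eta_t(x)},
\]
and the rule that an exchange $ij\to ji$ at bond $x$ adds $e_i-e_j$ to $K(x,\cdot)$. An exchange changes $K$ at no other bond. Note that $K(x,t)\cdot\one=-x$.

We fix densities $p=(p_0,\dots,p_m)$, all positive, with $p\cdot\one=1$. Constants $C$ and $\gamma>0$ may depend on $p$ and the rates, and may change from line to line.

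\section{Normal modes}\label{modes}

For $1\le r\le m$ and $\max_{i<r}\nu_i<z<\min_{i\ge r}\tau_i$, define $\phi_r(z)\in\RR^{m+1}$ by
\[
\phi_r(z)_i=\frac1{\tau_i-z}\quad(i\ge r),\qquad \phi_r(z)_i=\frac1{\nu_i-z}\quad(i<r).
\]
Powers and integer parts of vectors are taken componentwise, so that $\phi_r'(z)=\phi_r(z)^2$. The function $p\cdot\phi_r(z)$ increases from $-\infty$ to $\infty$. Let $z_r$ be its zero, and put $\phi_r=\phi_r(z_r)$. (For $m=2$ the $z_r$ are the Riemann invariants found by Cantini and Zahra \cite{CZ}.)

We have $z_1<\dots<z_m$. Indeed, if $z_{r+1}\le z_r$, then $\phi_{r+1}(z_r)$ is defined and $p\cdot\phi_{r+1}(z_r)<p\cdot\phi_r(z_r)=0$, which is impossible.

Let $\cC_r$ be the cone of vectors $n$ with $n_i\ge0$ for $i\ge r$ and $n_i\le0$ for $i<r$.

\begin{lemma}\label{cone}
For each $r$ the linear system
\begin{equation}\label{system}
w\cdot\phi_k=1\quad(1\le k\le m),\qquad w\cdot\phi_r^2=0
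\end{equation}
has a unique solution, and this solution lies in the interior of $\cC_r$.
\end{lemma}

\Proof
Treat $(z,\tau,\nu)$ as free parameters in the convex set given by $z_1<\dots<z_m$, $\tau_i>z_i$ and $\nu_i<z_{i+1}$.

First we show that no solution lies on the boundary of $\cC_r$. Suppose that $w\in\cC_r$ is a solution with $w_k=0$ for some $k\ge r$. (The case $k<r$ follows by reversing the order of the classes and the signs of $z$ and $w$.) Put
\[
g(z)=\sum_{i<r}\frac{w_i}{\nu_i-z}+\sum_{i>k}\frac{w_i}{\tau_i-z}-1,\qquad
\tilde g(z)=\sum_{r\le i<k}\frac{w_i}{\nu_i-z}.
\]
The equations $w\cdot\phi_r=w\cdot\phi_k=1$ give $g(z_r)\le0\le g(z_k)$. So $g$ is not identically $-1$, and it is therefore strictly convex. We have $g'(z_k)\ge0$, by convexity if $k>r$ and by the last equation in (\ref{system}) if $k=r$. Thus $g$ is strictly increasing to the right of $z_k$. If $k=m$ this is impossible, because $g$ is then non-increasing. If $k<m$, then $g+\tilde g$ is strictly increasing on $[z_k,z_{k+1}]$. But by (\ref{system}) it vanishes at both ends.

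The equation $w\cdot\phi_r=1$ bounds the solutions in $\cC_r$, locally uniformly in the parameters. Hence if there is a solution in $\cC_r$, the system is non-singular, since a line of solutions would meet the boundary. It follows that the set of parameters admitting a solution in $\cC_r$ is both open and closed. It is not empty: take $\tau_i=\nu_i=i$, let the $z_k$ come from any $p$, and put $w_i=p_i(i-z_r)$.
\done

By the lemma $\phi_1,\dots,\phi_m$ are linearly independent. They are orthogonal to $p$, so together with $\one$ they form a basis. Define the vector of \textit{currents} $J$ by $J\cdot\one=0$ and $J\cdot\phi_r=1$ for all $r$. Put
\begin{equation}\label{const}
\sigma_r^2=p\cdot\phi_r^2,\qquad c_r=\frac{J\cdot\phi_r^2}{\sigma_r^2},\qquad w_r=J-c_rp,\qquad \kappa_r=w_r\cdot\phi_r^3 .
\end{equation}
The vector $w_r$ solves (\ref{system}). So $\kappa_r>0$, and for $r<m$ we have $c_r<J_r/p_r<c_{r+1}$. In particular the speeds $c_r$ are distinct.

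Differentiating $p\cdot\phi_r(z_r)=0$ and $J\cdot\phi_r(z_r)=1$ with respect to $p$ gives $\phi_r\cdot dJ=c_r\,\phi_r\cdot dp$. So $\phi_r$ is the normal mode with speed $c_r$. Its height function is
\begin{equation}\label{height}
h_r(x,t)=t-K(x,t)\cdot\phi_r=-\hK(x,t)\cdot\phi_r,\qquad\text{where } \hK(x,t)=K(x,t)-tJ+xp.
\end{equation}
Since $\hK\cdot\one=0$, the vector $\hK$ is a fixed linear function of $(h_1,\dots,h_m)$.

\section{Interchangeability}\label{inter}

Fix $r$. Call the classes $i\ge r$ \textit{fast} and the others \textit{slow}. When only one mode is involved we drop the subscript $r$. The \textit{frozen} dynamics on a finite word of particles performs the exchanges between a fast and a slow particle, at the rates (\ref{rates}), and no others.

Number the fast particles from the right and call them \textit{rows}. Number the slow particles from the left and call them \textit{columns}. Row $k$ passes column $l$ an exponential time after row $k-1$ has passed column $l$ and row $k$ has passed column $l-1$. So the passing times are last-passage times. There is one cell for each pair that has yet to pass, and its weight is exponential with rate (\ref{rates}).

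\begin{theorem}\label{interthm}
Suppose that the particles of rows $k$ and $k+1$ are adjacent in the initial word. Under the frozen dynamics, exchanging their classes does not change the joint law of the passing times in all rows other than $k$. The same is true for columns.
\end{theorem}

With one slow class this is Weber's theorem \cite{W79}. Extensions to heterogeneous customers go back to \cite{W92}, and the symmetry is familiar in last-passage percolation. A short proof is given in Section \ref{interproof}. The next result is the simplest form of the way in which we use it.

\begin{corollary}\label{exact}
Start from any finite word. The time until every fast particle is to the right of every slow particle has the same law under the full dynamics as under the frozen dynamics.
\end{corollary}

\Proof
The distribution function of this time under the frozen dynamics solves the frozen backward equation. The full generator differs from the frozen one by exchanges of two adjacent fast, or two adjacent slow, particles. By Theorem \ref{interthm} these do not change the function. So it also solves the full backward equation.
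\done

\section{Last-passage estimates}\label{lpp}

From now on $N$ is a large parameter. A quantity is \textit{negligible} if it is $O(N^{-q})$ for every $q$. An event holds \textit{with overwhelming probability} if its complement has negligible probability. We write $Y\prec Y'$ if, for every $\delta>0$, we have $Y\le N^\delta Y'$ with overwhelming probability. Such bounds will be uniform in the other parameters, so that we can take union bounds over polynomially many of them.

Call the corners of cells \textit{vertices}. Label them by elements of $\ZZ^{m+1}$, so that crossing a row of class $i$ adds $e_i$ and crossing a column of class $j$ subtracts $e_j$. The bonds of the initial word form a down-right path of vertices, along which the labels have the same increments as $K$.

If $u$ and $v$ are the lower and upper corners of a rectangle of cells, let $G(u,v)$ be its last-passage time, and put
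\[
\hG(u,v)=G(u,v)-(v-u)\cdot\phi .
\]
By Theorem \ref{interthm} their laws depend only on $n=v-u\in\cC$, and we also write $G(n)$ and $\hG(n)$. We use three known results.

\begin{itemize}
\item[(A)] (Burke property \cite{BCS,E}.) Let $z$ be in the domain of $\phi(\cdot)$. Put independent exponential weights on the two lower sides of a rectangle, with rate $\tau_i-z$ across a row of class $i$ and rate $z-\nu_j$ across a column of class $j$. Let $G^z$ be the resulting last-passage time from the lower corner. Its increments along any down-right path are independent, with these same laws. Also $G(u,v)\le G^z(v)-G^z(u)$.

\item[(B)] (\cite{J00,LR}.) For a $k\times l$ rectangle of rate-one weights, with $k/l$ bounded away from $0$ and $\infty$, we have $\PP\big(G\le(\sqrt k+\sqrt l)^2-sk^{1/3}\big)\le Ce^{-\gamma s}$ for $s\ge0$.

\item[(C)] (\cite{DV}.) Suppose that all rows have one class and all columns have one class. Put
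\begin{equation}\label{coords}
\bar x(v)=-\frac{v\cdot\phi^2}{2(\kappa N)^{2/3}},\qquad \bar t(v)=\frac{v\cdot\phi^3}{\kappa N}.
\end{equation}
Then $(\kappa N)^{-1/3}\hG(u,v)$, as a function of $(\bar x(u),\bar t(u);\bar x(v),\bar t(v))$, converges in law to the directed landscape $\cL$, uniformly on compact subsets of $\{\bar t(u)<\bar t(v)\}$.
\end{itemize}

The directed landscape \cite{DOV} is continuous, is stationary in time, and is independent over disjoint time intervals. It satisfies $\cL(x,s;y,u)=\max_{x'}\{\cL(x,s;x',t)+\cL(x',t;y,u)\}$ for $s<t<u$. The KPZ fixed point started from $f$ is $\sup_x\{f(x)+\cL(x,0;y,t)\}$; see \cite{MQR,NQR}.

\begin{lemma}\label{rect}
Let $n\in\cC\cap\ZZ^{m+1}$ and $1+|n|\le R$.
\begin{itemize}
\item[(i)] $\hG(n)+\gamma(n\cdot\phi^2)^2/R\prec R^{1/3}$.
\item[(ii)] If $z$ is in a small fixed neighbourhood of $z_r$ and $|n\cdot\phi(z)^2|\le C$, then $|G(n)-n\cdot\phi(z)|\prec R^{1/3}$.
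\end{itemize}
\end{lemma}

\Proof
We use an identity of Rains, with the proof given in \cite{EJS}. Let $\theta>0$ be small. In (A), use the rates $\tau_i-z$ across the rows but $z+\theta-\nu_j$ across the columns. The resulting passage time $G'\ge G(n)$ is the sum of the weights on the lower side crossing the rows, plus the increments on the upper side crossing the columns. Tilting by the exponential of $\theta$ times the first sum gives the model in (A) with parameter $z+\theta$. Therefore
\[
\EE e^{\theta G(n)}\le\EE e^{\theta G'}
=\prod_{\text{rows}}\frac{\tau-z}{\tau-z-\theta}\prod_{\text{columns}}\frac{z+\theta-\nu}{z-\nu}
=\exp\int_z^{z+\theta}n\cdot\phi(z')\,dz' .
\]
Take $\theta$ to be a small multiple of $R^{-1/3}$, expand to second order, and use Markov's inequality. This gives the upper bound in (ii). With $z-z_r$ a small multiple of $-n\cdot\phi^2/R$, it gives (i).

For the lower bound, order the rows and the columns by class. Follow the curve on which $v\cdot\phi(z)^2$ is constant. It passes through a chain of at most $m+1$ homogeneous rectangles, whose side vectors sum to $n+O(1)$. Consider one of them, of size $k\times l$, and write $a=\tau-z$ and $b=z-\nu$. Then $k/a^2=l/b^2+O(1)$, so that
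\[
(\sqrt k+\sqrt l)^2/(a+b)=k/a+l/b+O(1).
\]
Now use (B) and superadditivity.
\done

Define $\psi(n)=\inf_z n\cdot(\phi(z)-\phi)$. Suppose that $|n-Rw|$ is at most a small multiple of $R$. Then the second derivative of $n\cdot\phi(z)$ near $z_r$ has order $R$, and the infimum is attained at distance of order $|n\cdot\phi^2|/R$ from $z_r$. So for such $n$,
\begin{equation}\label{psi}
-\psi(n)\asymp\frac{(n\cdot\phi^2)^2}{R},\qquad
|\nabla\psi(n)|\le C\frac{|n\cdot\phi^2|}{R},\qquad
|\hG(n)-\psi(n)|\prec R^{1/3}.
\end{equation}

\section{Forecasts}\label{forecast}

Put $D=\lfloor N^{1/10}\rfloor$. A forecast for mode $r$ is specified by an \textit{anchor} $(x_*,t_*)\in\RR\times[0,2N]$ and a list of at most $N$ \textit{targets} in $\ZZ^{m+1}$. The list must be non-increasing in every coordinate. For $0\le s\le t_*-D$, put
\[
R=t_*-s,\qquad y_s=x_*-cR,\qquad I(s)=\{y\in\ZZ:|y-y_s|\le R^{0.95}\}.
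\]
We call $I(s)$ the \textit{window}. The state at time $s$ is \textit{good} if, for all $y,y'\in I(s)$ and all targets $n$,
\begin{equation}\label{good}
|n-K(y,s)-Rw-(y-y_s)p|\le R^{0.94},\qquad |h(y,s)-h(y',s)|\le R^{0.89}.
\end{equation}
By Lemma \ref{cone}, each $n-K(y,s)$ is then in the interior of $\cC$, and (\ref{psi}) applies to it. Everything we say about good states remains true if the bounds in (\ref{good}) are exceeded by a constant.

Given a good state, take the word of particles between the two end bonds of $I(s)$, and label its vertices by $K(\cdot,s)$. \textit{Pad} it with fast particles on the left and slow particles on the right, so that every target is the label of a vertex. On the left we first place an \textit{inner block}, which brings the fast coordinates up to their smallest values among the targets. Beyond it we place further particles, in an order fixed in advance, so as to pass through the fast coordinates of each target. The right side is treated symmetrically.

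Run the frozen dynamics on the padded word from time $s$, with fresh randomness. The \textit{forecast} $\Gamma_s(n)$ is the time at which the cell with upper corner $n$ is completed, minus $n\cdot\phi$. By (\ref{height}),
\begin{equation}\label{Gamma}
\Gamma_s(n)=\max_{y\in I(s)}\big\{h(y,s)+\hG(K(y,s),n)\big\}.
\end{equation}
By Theorem \ref{interthm}, the joint law of the forecasts does not depend on the order within the inner blocks. By (\ref{psi}),
\begin{equation}\label{conc}
|\Gamma_s(n)-\Psi_s(n)|\prec R^{1/3},\qquad\text{where }
\Psi_s(n)=\max_{y\in I(s)}\big\{h(y,s)+\psi(n-K(y,s))\big\}.
\end{equation}

We need some simple properties of $\Psi_s$. The quantity $(n-K(y,s))\cdot\phi^2$ increases with $y$, by steps which are bounded above and below. By (\ref{good}) it equals $\sigma^2(y-y_s)+O(R^{0.94})$. In particular it is $O(1)$ for some $y\in I(s)$, so
\begin{equation}\label{range}
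\min_{I(s)}h(\cdot,s)-C\le\Psi_s(n)\le\max_{I(s)}h(\cdot,s).
\end{equation}
Let $B\ge1$ bound the oscillation of $h(\cdot,s)$ on the window. At a maximiser in (\ref{conc}) we have $|(n-K(y,s))\cdot\phi^2|\le C\sqrt{RB}$, and so $|y-y_s|\le CR^{0.945}$. A term with $y$ within $O(1)$ of an end of the window falls short of the maximum by at least $\gamma R^{0.9}$. Consequently,
\begin{equation}\label{ends}
\text{with overwhelming probability no such $y$ attains the maximum in (\ref{Gamma}).}
\end{equation}

Suppose that the state is also good for a second anchor and target $n'$, with $R'=(1+o(1))R$ and $|y_s'-y_s|=o(R^{0.95})$. Suppose that $B$ bounds the oscillation on both windows. Each maximiser lies in both windows, so (\ref{psi}) gives
\begin{equation}\label{lip}
|\Psi_s(n)-\Psi_s(n')|\le C|n-n'|\sqrt{B/R}+C|n-n'|^2/R,
\end{equation}
where each $\Psi_s$ is computed with its own anchor.

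\begin{proposition}\label{mart}
Let $F$ be a measurable function of the forecasts, with values in $[0,1]$. Let $U(s)$ be the expectation of $F(\Gamma_s)$ over the fresh randomness. Run the full dynamics from a good state at time $s_0$, and stop at $t_*-D$ or when the state ceases to be good. Then $U$ is the sum of a martingale and a process whose total variation is bounded by a negligible constant. The martingale jumps only when there is an exchange at a bond in the window.
\end{proposition}

\Proof
First, removing an end bond from the window changes $U$ negligibly. Indeed, by (\ref{ends}) we can drop the corresponding term from (\ref{Gamma}). The remaining terms form the forecast for the smaller window, up to the order within an inner block. The ends of $I(s)$ move $O(N)$ times, so these moves contribute negligibly.

Between moves, the frozen backward equation for the padded word says that $-\partial_sU$ is the sum, over all fast--slow exchanges possible in that word, of the rate times the change in the expectation of $F$. We compare this sum with the full generator applied to $U$.

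A fast--slow exchange at an interior bond of the window occurs in both, with the same rate and the same effect. It does not change the padding.

An exchange of two fast or two slow particles at an interior bond occurs only in the full dynamics. It does not change the padding, and all targets lie beyond the two rows or columns concerned. By Theorem \ref{interthm} it leaves $U$ unchanged.

An exchange at an end bond of the window in the padded word deletes one corner cell. This changes $U$ negligibly, by (\ref{ends}). An exchange at an end bond in the real system does not affect the forecast for the window with that bond removed. So it too changes $U$ negligibly.

No fast--slow exchange is possible within the padding, and real exchanges outside the window do not affect $U$. So the drift of $U$ is negligible, and Dynkin's formula completes the proof.
\done

We also need the limit law of a forecast. Say that the bond $x$ at time $s$ has \textit{rescaled position} $\sigma^2(x-cs)/(2(\kappa N)^{2/3})$. We rescale heights and forecasts by dividing by $(\kappa N)^{1/3}$. The \textit{standard forecast for time $t$} has anchor $(ct,t)$ and targets
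\begin{equation}\label{standard}
n_x=\lfloor tJ-xp\rfloor,\qquad |x-ct|\le N^{0.84}.
\end{equation}

\begin{proposition}\label{limit}
Let $0\le s<t\le N$ with $(t-s)/N\to\ell>0$. Consider deterministic states at time $s$ with $|\hK(\cdot,s)|\le N^{0.51}$ on the window of the standard forecast for time $t$. Suppose that on this window the rescaled heights $f_N$ satisfy $f_N(y)\le M(1+|y|)$, and that they converge locally uniformly to a continuous function $f$. Let $\bar\Gamma_N$ be the rescaled forecast $\Gamma_s(n_x)$, as a function of the rescaled position of $x$ at time $t$. Then $\bar\Gamma_N$ converges in law, locally uniformly, to
\[
y\mapsto\sup_x\{f(x)+\cL(x,0;y,\ell)\},
\]
and $\sup_y\bar\Gamma_N(y)/(1+|y|)$ is tight.
\end{proposition}

This is proved in Section \ref{limitproof}.

\section{Independent KPZ fixed points}\label{mainsec}

Define the rescaled height of mode $r$ by
\[
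H^N_r(t,y)=(\kappa_rN)^{-1/3}\,h_r\Big(\big\lfloor c_rNt+2\sigma_r^{-2}(\kappa_rN)^{2/3}y\big\rfloor,\,Nt\Big).
\]

\begin{theorem}\label{main}
Fix rates of the form (\ref{rates}) and positive densities $p$. For each $N$, start the process from a possibly random configuration such that, for every $q\ge1$,
\begin{equation}\label{initial}
\EE\big|\hK(x,0)-\hK(y,0)\big|^q\le C_q|x-y|^{q/2}\qquad(x,y\in\ZZ),
\end{equation}
with $C_q$ independent of $N$. Suppose that $(H_r^N(0,\cdot))_{r\le m}$ converges in law, locally uniformly, to continuous functions $(f_r)_{r\le m}$. Then
\[
H_r^N(t,y)\ \longrightarrow\ \sup_x\{f_r(x)+\cL_r(x,0;y,t)\},
\]
where $\cL_1,\dots,\cL_m$ are independent directed landscapes, independent of $(f_r)$. The convergence is in law, locally uniformly in $y$. It holds jointly for all $r$, for any finite set of times $t>0$, and with the initial profiles.
\end{theorem}

\Proof
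To simplify notation we take the times to be at most 1. Replace the initial configuration and the Poisson clocks by the periodic extensions of their restrictions to $(-N^2,N^2]$. The rates are bounded, so with overwhelming probability this changes nothing in $|x|\le N^{3/2}$ up to time $N$. We may now take union bounds over all bonds. By (\ref{initial}), uniformly for $|x-y|\le CN^{3/2}$,
\begin{equation}\label{init2}
|\hK(x,0)-\hK(y,0)|\prec|x-y|^{1/2}.
\end{equation}
The number of exchanges at a bond in a unit time interval is $\prec1$. So it is enough to consider integer times.

For integers $x$ and $0\le s\le N$, let $n(x,s)=K(x,s)+\lfloor Dw\rfloor$. With this target we always use the anchor $(x+cD,s+D)$.

\medskip
\textit{Claim 1:} For every mode, uniformly in $x$ and in integers $0\le u\le s\le N$, with overwhelming probability the state at time $u$ is good for the target $n(x,s)$, and
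\begin{equation}\label{HL}
|h(x,s)-\Psi_u(n(x,s))|\prec(s-u)^{1/3}+D.
\end{equation}

\textit{Proof of Claim 1:}
Fix a small $\delta>0$. First take the anchor $(x+cD,s+D)$ and a deterministic target $n$, and condition on a good state at time $u$. Put $R=s+D-u$. Apply Proposition \ref{mart} with $F$ the indicator that the forecast differs from $\Psi_u(n)$ by more than $N^\delta R^{1/3}$. By (\ref{conc}), $U(u)$ is negligible. So with overwhelming probability, either the state ceases to be good during $[u,s]$, or $U(s)\le1/2$. In the second case (\ref{conc}) at time $s$ gives
\begin{equation}\label{stable}
|\Psi_s(n)-\Psi_u(n)|\le2N^\delta R^{1/3}.
\end{equation}
Take a union bound over $r,u,s$, over $x$ in one period and over $|n|\le N^3$. Intersect with the events that (\ref{init2}), and the bound on exchanges in unit time, hold with the factor $N^\delta$. The rest of the argument is deterministic, on this event.

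We prove by induction on $t\le N$ that
\begin{equation}\label{boot}
|h_r(x,s)-h_r(x',s')|\le\big(|x-x'|+|s-s'|\big)^{3/4}+D^{0.88}
\end{equation}
for all $r$, all integers $s,s'\in[0,t]$ and all $|x-x'|\le N^{3/2}$. For $t=0$ this follows from (\ref{init2}).

Assume it for $t-1$. Then it holds with an extra factor 2 for real times up to $t$. Since the modes determine $\hK$, it holds for $\hK$ with an extra factor $C$. Hence for each $s\le t$, the state is good for the target $n(x,s)$ throughout $[0,s]$, and (\ref{stable}) applies. Fix a mode and put $g(x,s)=\Psi_s(n(x,s))$.

We first show that for $s\le s'\le t$ and $\rho=|x-x'|+s'-s+D$,
\begin{equation}\label{greg}
|g(x,s)-g(x',s')|\le CN^\delta\rho^{0.74}.
\end{equation}
The two targets differ by $O(\rho)$, and so do the two anchors. We use (\ref{stable}) to move both forecasts back to a common time $u$. There are three cases.

If $s\ge\rho^{2.2}$, take $u=s-\lfloor\rho^{2.2}\rfloor$. Then $R\asymp\rho^{2.2}$, and the induction hypothesis allows $B=CR^{3/4}$ in (\ref{lip}). The total error is at most $C(\rho R^{-1/8}+\rho^2/R+N^\delta R^{1/3})$.

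If $\rho^{1.4}<s<\rho^{2.2}$, take $u=0$. By (\ref{init2}) we can take $B=CN^\delta R^{1/2}$. The total error is at most $CN^\delta(\rho R^{-1/4}+\rho^2/R+R^{1/3})$.

If $s\le\rho^{1.4}$, take $u=0$ and use (\ref{range}) and (\ref{init2}). The total error is at most $CN^\delta\rho^{0.7}$.

In each case we obtain (\ref{greg}).

Next we compare $g$ with $h$. Taking $y=x$ in the definition of $\Psi_s$ gives $g(x,s)\ge h(x,s)-C$. Now let $y$ be a maximiser in that definition, so that $|y-x|\le D$. Since $K(\cdot,s)\cdot\phi^2$ is monotone with steps bounded away from zero, (\ref{psi}) and (\ref{greg}) give
\[
\gamma\,|x-y|^2/D\le h(y,s)-g(x,s)+C\le g(y,s)-g(x,s)+C\le CN^\delta D^{0.74}.
\]
Also $g(x,s)\le h(y,s)\le h(x,s)+C|x-y|$. Therefore
\begin{equation}\label{gh}
|g(x,s)-h(x,s)|\le CN^\delta D^{0.87}.
\end{equation}
For small $\delta$ and large $N$, (\ref{greg}) and (\ref{gh}) imply (\ref{boot}) for $t$. This completes the induction. Claim 1 now follows from (\ref{stable}) and (\ref{gh}).

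\medskip
\textit{Claim 2:} Let $s_*=\lfloor N^{0.96}\rfloor$. Uniformly for $|x|\le CN$ and $s\le N$,
\begin{equation}\label{global}
|\hK(x,s)|\prec N^{1/2},\qquad
|h_r(x,s_*)-h_r(\lfloor x-c_rs_*\rfloor,0)|\prec N^{0.32}.
\end{equation}

\textit{Proof of Claim 2:}
Use Claim 1 with $u=0$. The first bound follows from (\ref{range}) and (\ref{init2}). It shows in turn that $(n(x,s_*)-K(y,0))\cdot\phi^2$ differs from $\sigma^2d$ by $\prec N^{1/2}$, where $d=y-x+cs_*$. So in the definition of $\Psi_0$, a displacement $d$ gains $\prec1+|d|^{1/2}$ in initial height. It loses at least $\gamma d^2/s_*$ once $|d|\ge N^{0.51}$. The loss at $d=O(1)$ is $\prec N/s_*$. Optimising over $d$ gives an error $\prec s_*^{1/3}$, as required.

\medskip
\textit{Claim 3:} Let $s_*\le s_0<t\le N$ be integers with $t-s_0\asymp N$. For each $r$ let $\bar\Gamma^r$ be the rescaled standard forecast for time $t$, made at time $s_0$. Let $\bar h^r$ be the rescaled height $h_r(\cdot,t)$ on the same range of positions. Let $F_1,\dots,F_m$ take values in $[0,1]$ and be Lipschitz for the supremum norm, uniformly in $N$. Then
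\begin{equation}\label{factor}
\EE\Big[\prod_rF_r(\bar h^r)\,\Big|\,\cF_{s_0}\Big]-\prod_r\EE\big[F_r(\bar\Gamma^r)\,\big|\,\cF_{s_0}\big]\longrightarrow0
\end{equation}
in probability, where $(\cF_s)$ is the filtration of the process.

\textit{Proof of Claim 3:}
Put $s_1=t-\lfloor N^{0.9}\rfloor$. By (\ref{global}), and since $0.84<0.9\times0.94$, with overwhelming probability the state is good for all $m$ standard forecasts throughout $[s_0,s_1]$. The windows are centred at the points $c_rs$ and have width $O(N^{0.95})$. The speeds are distinct and $s\ge s_*$, so the windows are disjoint.

Let $U_r$ be the process of Proposition \ref{mart} for mode $r$ and the function $F_r$. Stop all the $U_r$ when the state first fails to be good for one of them. Their martingale parts are bounded, have finite variation and have no common jumps. So the product of these martingales is a martingale. Thus the second term in (\ref{factor}) differs from $\EE[\prod_rU_r(s_1)\mid\cF_{s_0}]$ by a quantity tending to 0 in probability.

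At time $s_1$ we have $R\asymp N^{0.9}$. By (\ref{conc}) and Claim 1,
\[
|\Gamma_{s_1}(n_x)-\Psi_{s_1}(n_x)|\prec N^{0.3},\qquad |h(x,t)-\Psi_{s_1}(n(x,t))|\prec N^{0.3}.
\]
By (\ref{global}) we can apply (\ref{lip}) with $|n_x-n(x,t)|\prec N^{1/2}$ and $B\prec N^{1/2}$. Hence $|\Gamma_{s_1}(n_x)-h(x,t)|\prec N^{0.3}$, uniformly in $x$. This vanishes after rescaling. So $U_r(s_1)-F_r(\bar h^r)\to0$ in probability, which gives Claim 3.

\medskip
We can now finish by induction over the given times. Call the rescaled profiles at time $s$ \textit{tame} if, for each $r$, the supremum of the rescaled height divided by $1+|y|$, over the bonds $|x-c_rs|\le N$, is tight. The initial profiles are tame, by (\ref{initial}) and Kolmogorov's criterion on dyadic intervals. By Claim 2 the profiles at time $s_*$ are tame and have the same limits $f_r$.

Suppose that we have joint convergence up to a time $s_0$, and tameness at $s_0$. Let $t$ be the next of the given times, before rescaling. By Skorokhod representation and (\ref{global}), Proposition \ref{limit} applies conditionally on $\cF_{s_0}$. Together with Claim 3, it shows that the conditional law of the $m$ profiles at time $t$ converges to the product of the $m$ transition laws of the KPZ fixed point.

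It remains to check tameness at time $t$. For $|x-c_rt|\le N^{0.84}$, use the last part of Proposition \ref{limit}, and Claim 3 with $F_r(f)=\min\{1,\sup_y(f(y)-M(1+|y|))_+\}$. Outside this range $|y|\ge\gamma N^{0.17}$, while the rescaled height is $\prec N^{1/6}$ by (\ref{global}).
\done

\section{Proof of the limit law for forecasts}\label{limitproof}

In this section we prove Proposition \ref{limit}. We order both inner blocks by class. The last-passage array then consists of a bounded number of homogeneous pieces, apart from $O(N^{0.95})$ rows and columns at each end. The plan is to apply (C) to each piece.

For a vertex $v$ put $X(v)=-v\cdot\phi^2$ and $T(v)=v\cdot\phi^3$. Crossing a row decreases $X$, crossing a column increases $X$, and both increase $T$. All these steps are bounded above and below in size. The starting vertices $K(y,s)$ have
\[
X=\sigma^2(y-cs)+O(N^{0.51}),\qquad T=\kappa s+O(N^{0.95}),
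\]
and the targets $n_x$ have
\[
X=\sigma^2(x-ct)+O(1),\qquad T=\kappa t+O(N^{0.84}).
\]
So rescaled positions agree with the coordinate $\bar x$ of (\ref{coords}), up to $o(1)$.

For a large constant $C_1$, call $\{|X|\le C_1N^{0.95}\}$ the \textit{strip}. By Lemma \ref{rect}(i), with overwhelming probability every path that leaves the strip loses at least $\gamma N^{0.9}$. On the other hand the forecasts are at least $-CN^{0.51}$, by (\ref{conc}) and (\ref{range}). So we may ignore such paths.

On the intersection of the strip with one row or column, $T$ varies by $O(N^{0.95})$. The inner blocks contain $(t-s)|w_i|+O(N^{0.95})$ particles of class $i$. So each boundary between classes meets the strip where $T=\kappa s+\theta(t-s)+O(N^{0.95})$, for a constant $\theta$.

We can therefore divide the strip into a bounded number of layers, using down-right paths on which $T$ is constant up to $O(1)$. We call these paths \textit{cuts}. The layers are alternately \textit{thin}, with thickness of order $N^{0.95}$, and \textit{thick}, with thickness of order $N$. The first and last layers are thin. In each thick layer all rows have one class and all columns have one class. The $\bar t$-thicknesses of the thick layers have limits which sum to $\ell$.

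A path crosses a cut through one of its edges. Split the path there, using one endpoint of the edge for the part before and the other for the part after. This changes the centring by $O(1)$. Conversely, passage times over successive layers can be concatenated. So, up to $O(1)$, the forecast is a maximum over crossing points of the initial height plus one term $\hG(u,v)$ for each layer.

\medskip
\textit{Thin layers.} By Lemma \ref{rect}(i), with overwhelming probability and for all endpoints $u,v$,
\begin{equation}\label{thin}
(\kappa N)^{-1/3}\hG(u,v)\le o(1)-\gamma N^{0.05}|\bar x(u)-\bar x(v)|^2 .
\end{equation}
By Lemma \ref{rect}(ii), the left side is $o(1)$ in absolute value whenever $X(u)-X(v)=O(1)$.

\medskip
\textit{Thick layers.} Extend the weights in each thick layer to an infinite homogeneous array, independently for the different layers. This can only increase passage times. It does not change them when the $\bar x$-coordinates of the endpoints are bounded, since by Lemma \ref{rect} the optimal path then stays in the strip with overwhelming probability. By (C), the rescaled passage times converge locally uniformly to independent landscapes.

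We also claim that for every $M'$ there is a tight sequence $Z_N$ such that, for all $u$ and $v$ on the two cuts,
\begin{equation}\label{thick}
(\kappa N)^{-1/3}\hG(u,v)\le-M'|\bar x(u)-\bar x(v)|+Z_N\big(1+|\bar x(u)|+|\bar x(v)|\big)^{2/3}.
\end{equation}
To see this, apply (A) in a rectangle containing the layer, with $z=z_r\pm\frac12M'(\kappa N)^{-1/3}$. The left side of (\ref{thick}) is at most
\[
Y(u,v)=(\kappa N)^{-1/3}\big(G^z(v)-G^z(u)-(v-u)\cdot\phi\big),
\]
whose mean is $\mp M'(\bar x(v)-\bar x(u))+O(1)$. Take $u_0$ and $v_0$ on the two cuts with $X=O(1)$. The negative part of $Y(u_0,v_0)$ has bounded mean, by (B). So $Y(u_0,v_0)$ is tight. Along each cut the centred increments of $G^z$ are independent with bounded variance. By Kolmogorov's inequality on dyadic ranges, their rescaled sums are bounded by a tight multiple of $(1+|\bar x|)^{2/3}$. Using the better of the two signs gives (\ref{thick}).

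\medskip
Now take $M'=M+2$ and add (\ref{thin}) and (\ref{thick}) over the layers. Let $x_0,\dots,x_k=y$ be the $\bar x$-coordinates of the start, the crossing points and the target. The rescaled value of a path through these points is at most
\[
M(1+|x_0|)-M'\sum_i|x_i-x_{i-1}|+Z'_N\sum_i(1+|x_i|)^{2/3},
\]
with $Z_N'$ tight. This proves the linear bound on $\bar\Gamma_N$.

For $y$ in a compact set, a path with all $x_i$ near $y$ gives a tight lower bound. So the last display also shows that the optimal $x_i$ are tight. When the $x_i$ are restricted to a compact set, the thin layers act as the identity in the limit, and the thick layers converge uniformly. The composition rule for $\cL$ now gives the stated limit. \done

\section{Proof of interchangeability result}\label{interproof}

We prove Theorem \ref{interthm} for rows; columns follow by reflection. The proof is an intertwining of the kind used by Petrov and Saenz \cite{PS}.

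The fast particles ahead of the pair are not affected by it, so we condition on their motion. Those behind the pair are affected only through its rear member. It is therefore enough to show that the law of the rear member's trajectory is unchanged.

Number the slow particles to the right of the pair $1,2,\dots$. Let the front and rear members pass the $i$th of them at rates $\alpha_i$ and $\beta_i$. By (\ref{rates}), $\alpha_i-\beta_i$ does not depend on $i$. Let $k$ and $l$ be the numbers they have passed. Then $l\le k\le b$, where $b$ is a non-decreasing step function of time, determined by the particles ahead. For fixed $b$ the generator is
\[
Lf(k,l)=\alpha_{k+1}1_{k<b}\big(f(k+1,l)-f(k,l)\big)+\beta_{l+1}1_{l<k}\big(f(k,l+1)-f(k,l)\big).
\]
Let $\tilde L$ be the generator with $\alpha$ and $\beta$ exchanged.

Put $\nabla f(k,l)=f(k,l)-f(k-1,l)$ for $k>l$, and $\nabla f(k,k)=f(k,k)-f(k-1,k-1)$. For $k>l$,
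\[
\nabla Lf(k,l)=\alpha_{k+1}1_{k<b}\nabla f(k+1,l)+\beta_{l+1}\nabla f(k,l+1)-(\alpha_k+\beta_{l+1})\nabla f(k,l).
\]
Define a linear map $\Lambda$, which does not depend on $b$, by
\[
\Lambda f(l,l)=f(l,l),\qquad \nabla\Lambda f(k,l)=\Theta(k,l)\nabla f(k,l),\qquad\text{where }\Theta(k,l)=\prod_{l<i\le k}\frac{\beta_i}{\alpha_i}.
\]
We have
\[
\alpha_{k+1}\Theta(k+1,l)=\beta_{k+1}\Theta(k,l),\qquad \beta_{l+1}\Theta(k,l+1)=\alpha_{l+1}\Theta(k,l),
\]
and $\alpha_k+\beta_{l+1}=\beta_k+\alpha_{l+1}$. So $\nabla L\Lambda f=\Theta\nabla\tilde Lf$ for $k>l$. Also $L\Lambda f(l,l)=\tilde Lf(l,l)$. Hence $L\Lambda=\Lambda\tilde L$.

The map $\Lambda$ fixes constants, commutes with multiplication by functions of $l$, and does not change values at the initial state $(0,0)$. So the finite-dimensional distributions of $l$ are the same under $L$ and $\tilde L$. \done

\section{Summary and examples}\label{examples}

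Theorem \ref{main} says that the modes evolve independently, given their initial profiles. In the examples below the limiting initial profiles are independent too. We use two known identities. The variable $\sup_x\cL(x,0;0,1)$ is $2^{-2/3}$ times a GOE Tracy--Widom variable \cite{J03}. If $f$ is an independent two-sided Brownian motion of variance 2, then $\sup_x\{f(x)+\cL(x,0;0,1)\}$ has the Baik--Rains law \cite{CFS}.

\subsection{Periodic configurations}
If the initial configuration is periodic with densities $p$, then $\hK(\cdot,0)$ is bounded and every $f_r$ is $0$. So for any $m$ and any rates (\ref{rates}), the limit consists of $m$ independent KPZ fixed points with flat initial condition. This gives the second part of Theorem \ref{twothm}.

\subsection{Product stationary distributions}
Let $v_0<\dots<v_m$ and take $\tau_i=\nu_i=v_i$. This is Karimipour's model \cite{Ka}. The case $v=(-1,0,1)$ is the asymmetric dynamics in the lattice gas of Fritz and T\'oth \cite{FT}. Every i.i.d.\ law is stationary, because the difference between the rates of $ij\to ji$ and $ji\to ij$ is $v_i-v_j$, which telescopes.

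Here $\phi_{r,i}=1/(v_i-z_r)$, and with $\bar v=\sum_ip_iv_i$ we find
\[
J_i=p_i(v_i-\bar v),\qquad c_r=z_r-\bar v,\qquad\kappa_r=\sigma_r^2 .
\]
For $r\ne k$ we have $\sum_ip_i\phi_{r,i}\phi_{k,i}=p\cdot(\phi_r-\phi_k)/(z_r-z_k)=0$. By Donsker's theorem the $f_r$ are independent Brownian motions of variance 2. So the stationary process converges to $m$ independent stationary KPZ fixed points.

\subsection{The stationary AHR model}\label{ahr}
We return to the notation of Section \ref{two}. We have $z_1=a$ and $z_2=1-b$, so $a+b<1$. Unless $\alpha+\beta=1$, the stationary distributions are not product measures. They come from the matrix construction of \cite{DEHP,DJLS}, which we recall in the form that we need.

For words $\omega$ in the letters 2 and 0 there are positive weights $\langle\omega\rangle$, with $\langle\emptyset\rangle=1$, such that
\[
\langle\omega20\omega'\rangle=\langle\omega2\omega'\rangle+\langle\omega0\omega'\rangle,\qquad
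\beta\langle\omega2\rangle=\langle\omega\rangle=\alpha\langle0\omega\rangle .
\]
Put
\[
x_2=b(1-a),\qquad x_1=(1-a/\alpha)(1-b/\beta),\qquad x_0=a(1-b).
\]
A \textit{block} is a 1 followed by such a word $\omega$. If $S$ is its vector of class counts, give it probability $\langle\omega\rangle\prod_ix_i^{S_i}$.

These probabilities sum to 1. Indeed, for symbols with $\mathsf{DE}=\mathsf D+\mathsf E$ we have
\[
(1-x_2\mathsf D-x_0\mathsf E)^{-1}=(1-a\mathsf E)^{-1}(1-b\mathsf D)^{-1},
\]
which gives the identity for formal power series. Since $a+b<1$, the pair $(a,b)$ is the least non-negative solution of $a=x_0/(1-b)$, $b=x_2/(1-a)$. So $a$ and $b$ are convergent series in $(x_0,x_2)$ with non-negative coefficients, and the identity holds numerically. It holds in a neighbourhood of $(x_0,x_2)$, so $S$ has an exponential tail.

Let $P$ be the translation-invariant renewal law made of independent blocks. Put $(y_0,y_1,y_2)=(-x_0,0,x_2)$. By the relations for the weights, the net flow of probability into a finite word $\omega ij\omega'$, due to the bond between $i$ and $j$, is
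\[
y_jP(\omega i\omega')-y_iP(\omega j\omega').
\]
Add a letter at each end of a given word, and sum over all the bonds and over the two added letters. The sum telescopes to $0$. So $P$ is stationary.

Now $\partial\log x_i/\partial z_r=-\phi_r(z_r)_i$. Differentiating the total probability of a block once and twice therefore gives
\[
\EE[S\cdot\phi_r]=0,\qquad \EE[(S\cdot\phi_r)(S\cdot\phi_k)]=1_{r=k}\,\EE[S\cdot\phi_r^2].
\]
The first identity shows that $P$ has densities $p$. The standard moment bounds for renewal-reward processes give (\ref{initial}). By the second identity and the functional central limit theorem for such processes, $f_1$ and $f_2$ are independent Brownian motions of variance 2.

So for all $\alpha,\beta>0$ and all positive densities, the stationary AHR model converges to two independent stationary KPZ fixed points. This completes the proof of Theorem \ref{twothm}.

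By stationarity, the spatial increments of $H^N_r(t,\cdot)$ have bounded moments. So their covariances with the increments of $H^N_k(0,\cdot)$ also converge. The limit is $0$ for $k\ne r$, and is the covariance for the stationary KPZ fixed point for $k=r$. This is the prediction of \cite{FSS} for the correlations of each mode along its own characteristic, in integrated form.

\subsection{Limitations}
For $m\ge3$ we need the additive form (\ref{rates}), and throughout we assume that the macroscopic densities are constant. Moreover, $J\cdot\phi_r$ is constant on the hyperplane of densities which share a value of $z_r$. So in these models the current of one mode contains no square of another mode, although it does in general contain the product of the two. The decoupling hypothesis for systems with such squared terms, and the L\'evy modes that they can produce \cite{Sp}, are not covered.

\begin{thebibliography}{99}\small
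\bibitem{AHR} P.~F. Arndt, T. Heinzel and V. Rittenberg, Spontaneous breaking of translational invariance and spatial condensation in stationary states on a ring I, \textit{J. Stat. Phys.} 97 (1999).
\bibitem{BCS} M. Bal\'azs, E. Cator and T. Sepp\"al\"ainen, Cube root fluctuations for the corner growth model associated to the exclusion process, \textit{Electron. J. Probab.} 11 (2006).
\bibitem{vB} H. van Beijeren, Exact results for anomalous transport in one-dimensional Hamiltonian systems, \textit{Phys. Rev. Lett.} 108 (2012).
\bibitem{BFS} C. Bernardin, T. Funaki and S. Sethuraman, Derivation of coupled KPZ--Burgers equation from multi-species zero-range processes, \textit{Ann. Appl. Probab.} 31 (2021).
\bibitem{BYZ} A. Bou-Rabee, Z. Yang and L. Zhang, Strong KPZ universality for the last-passage percolation, preprint (2026).
\bibitem{CGMO} G. Cannizzaro, P. Gon\c{c}alves, R. Misturini and A. Occelli, From ABC to KPZ, \textit{Probab. Theory Related Fields} (2025).
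\bibitem{C} L. Cantini, Inhomogeneous multispecies TASEP on a ring with spectral parameters, preprint (2016).
\bibitem{CZ} L. Cantini and A. Zahra, Hydrodynamic behavior of the two-TASEP, \textit{J. Phys. A} 55 (2022).
\bibitem{CGHSU} Z. Chen, J. de Gier, I. Hiki, T. Sasamoto and M. Usui, Limiting current distribution for a two species asymmetric exclusion process, \textit{Comm. Math. Phys.} 395 (2022).
\bibitem{CFS} S. Chhita, P.~L. Ferrari and H. Spohn, Limit distributions for KPZ growth models with spatially homogeneous random initial conditions, \textit{Ann. Appl. Probab.} 28 (2018).
\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag, The directed landscape, \textit{Acta Math.} 229 (2022).
\bibitem{DV} D. Dauvergne and B. Vir\'ag, The scaling limit of the longest increasing subsequence, preprint (2021).
\bibitem{DEHP} B. Derrida, M.~R. Evans, V. Hakim and V. Pasquier, Exact solution of a 1D asymmetric exclusion model using a matrix formulation, \textit{J. Phys. A} 26 (1993).
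\bibitem{DJLS} B. Derrida, S.~A. Janowsky, J.~L. Lebowitz and E.~R. Speer, Exact solution of the totally asymmetric simple exclusion process: shock profiles, \textit{J. Stat. Phys.} 73 (1993).
\bibitem{E} E. Emrah, Limit shapes for inhomogeneous corner growth models with exponential and geometric weights, \textit{Electron. Commun. Probab.} 21 (2016).
\bibitem{EJS} E. Emrah, C. Janjigian and T. Sepp\"al\"ainen, Optimal-order exit point bounds in exponential last-passage percolation via the coupling technique, \textit{Probab. Math. Phys.} 4 (2023).
\bibitem{FM} P.~A. Ferrari and J.~B. Martin, Stationary distributions of multi-type totally asymmetric exclusion processes, \textit{Ann. Probab.} 35 (2007).
\bibitem{FG} P.~L. Ferrari and S. Gernholt, Decoupling and decay of two-point functions in a two-species (T)ASEP, preprint (2025).
\bibitem{FSS} P.~L. Ferrari, T. Sasamoto and H. Spohn, Coupled Kardar--Parisi--Zhang equations in one dimension, \textit{J. Stat. Phys.} 153 (2013).
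\bibitem{FT} J. Fritz and B. T\'oth, Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas, \textit{Comm. Math. Phys.} 249 (2004).
\bibitem{J00} K. Johansson, Shape fluctuations and random matrices, \textit{Comm. Math. Phys.} 209 (2000).
\bibitem{J03} K. Johansson, Discrete polynuclear growth and determinantal processes, \textit{Comm. Math. Phys.} 242 (2003).
\bibitem{Ka} V. Karimipour, Multispecies asymmetric simple exclusion process and its relation to traffic flow, \textit{Phys. Rev. E} 59 (1999).
\bibitem{LR} M. Ledoux and B. Rider, Small deviations for beta ensembles, \textit{Electron. J. Probab.} 15 (2010).
\bibitem{MP} J.~B. Martin and B. Prabhakar, Fixed points for multi-class queues, arXiv preprint (2010).
\bibitem{MQR} K. Matetski, J. Quastel and D. Remenik, The KPZ fixed point, \textit{Acta Math.} 227 (2021).
\bibitem{NQR} M. Nica, J. Quastel and D. Remenik, One-sided reflected Brownian motions and the KPZ fixed point, \textit{Forum Math. Sigma} 8 (2020).
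\bibitem{PS} L. Petrov and A. Saenz, Rewriting history in integrable stochastic particle systems, \textit{Comm. Math. Phys.} 405 (2024).
\bibitem{Sp} H. Spohn, Nonlinear fluctuating hydrodynamics for anharmonic chains, \textit{J. Stat. Phys.} 154 (2014).
\bibitem{W79} R.~R. Weber, The interchangeability of $\cdot/M/1$ queues in series, \textit{J. Appl. Probab.} 16 (1979).
\bibitem{W92} R.~R. Weber, The interchangeability of tandem queues with heterogeneous customers and dual service times, \textit{Adv. Appl. Probab.} 24 (1992).
\end{thebibliography}

\end{document}
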